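\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Pst}{\mathcal{P}_*}
\newcommand{\eps}{\varepsilon}

\title[Jumps and coalescence: long-time behaviour]{Random jumps and coalescence in the continuum: universal long-time behaviour of an infinite system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of infinitely many particles in $\R^d$ that jump and merge in pairs. The rates may contain many-body interactions of finite range, and the merged particle may be displaced. No duality, monotonicity or correlation inequality is assumed. For every non-empty translation invariant initial state with finite local moments, the density is asymptotic to a constant multiple of $t^{-1/2}$ if $d=1$, of $t^{-1}\log t$ if $d=2$, and of $t^{-1}$ if $d\ge3$. The constants are identified, and for $d\le2$ they depend only on the covariance of the free jumps. The rescaled system converges to the Arratia flow if $d=1$ and to a Poisson state if $d\ge 2$. The class includes the Kozitsky--Pilorz model with compactly supported kernels and a coalescence rate bounded below near contact.
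\end{abstract}
\maketitle

\section{Introduction}

A system of diffusing particles that merge on encounter becomes more and more dilute. It is expected to forget its initial state and most of its microscopic rules. The basic examples are the Arratia flow of coalescing Brownian motions \cite{A79} and instantly coalescing simple random walks on $\Z^d$. For the latter, Bramson and Griffeath \cite{BG} proved that the density is asymptotic to
\begin{equation}\label{BG}
\frac1{\sqrt{\pi t}}\quad(d=1),\qquad \frac{\log t}{\pi t}\quad(d=2),\qquad \frac{\mathrm{const}}{t}\quad(d\ge3).
\end{equation}
The rescaled configuration converges to that of the Arratia flow for $d=1$, and to a Poisson state for $d\ge2$, see \cite{A79,A81}.

Kozitsky and Pilorz \cite{KP} proposed a continuum counterpart of these models, in which the jumping particles repel each other and a merging pair is replaced by a particle at a new location. They constructed its evolution on a bounded time interval and suggested studying it at other scales of space and time. Such a study was made numerically in \cite{KOP}, on the basis of a kinetic equation, cf.\ \cite{Pi}. Here we ask whether the particle system itself obeys the laws \eqref{BG}, and whether it approaches the Arratia flow.

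The proofs of \eqref{BG} known to us use special structure. Duality with the voter model underlies \cite{BG,A81} and the extension to general graphs in \cite{HLYZ}. Van den Berg and Kesten \cite{BK1,BK2} allowed a jumping particle to be removed with a probability that increases with the occupation of the target site. They treated $d\ge6$, and then $d\ge3$ with bounded occupation numbers. Tribe and Zaboronski \cite{TZ} used negative association to handle on-site coalescence at a finite rate for $d\ge3$. They also stated the expectation that the planar law, studied for instant coalescence in \cite{LTZ}, is universal over reaction mechanisms. In all these models a particle moves freely for as long as it lives. In the continuum, the kinetic limits of \cite{LN,HR2,HR} describe a bounded number of mean free times, starting from dilute and independently placed particles.

In the model of \cite{KP}, every encounter changes the paths of the survivors, so these tools are not available. The main result of this work (Theorems \ref{T2} and \ref{T3}, Corollary \ref{Cor}) is that the whole picture above nevertheless holds, with sharp constants and in every dimension. We prove it for a general class of finite-range dynamics, and with no mixing assumption on the initial state.

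The proof starts from a Lyapunov function. An encounter changes a slowly varying observable only a little, while with positive probability it leads to the loss of a particle. A bounded corrector turns this remark into a comparison of all correlation measures with those of independent walks. This gives upper bounds of the right order, uniformly in the initial configuration (Theorem \ref{T1}). For $d\ge2$, these bounds lead to a reaction--diffusion equation for the rescaled density. We then follow individual particles through the unbounded number of preceding mean free times, and show that the solution starts from $+\infty$. For $d=1$, the same bounds show that two particles can exchange their order only a tight number of times, which forces their Brownian limits to coalesce.

Section \ref{S2} contains notation and facts on random walks. The model and the theorems are stated in Section \ref{S3}. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

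\section{Preliminaries}\label{S2}

Let $\Gamma$ be the set of locally finite integer-valued measures on $\R^d$, with the vague topology. We regard $\gamma\in\Gamma$ as a set of particles, several of which may share a position. Balls $B_r(x)$ are closed, and $B_r=B_r(0)$. A \emph{cell} is a cube $z+[0,1)^d$ with $z\in\Z^d$. For $f:(\R^d)^n\to\R$, we set
\[
S(f)=\sum_{\bx}f(\bx),\qquad \|f\|_*=\sum_{Q}\sup_Q|f|.
\]
Here $\bx=(x_1,\dots,x_n)$ runs over the ordered $n$-tuples of distinct particles of $\gamma$, and $Q$ over the products of $n$ cells. Thus the mean of $S(f)$ is the integral of $f$ against the $n$-th correlation measure.

Let $\Pst$ be the set of probability measures on $\Gamma$ under which each moment of $\gamma(Q)$ is bounded uniformly over the cells $Q$. It contains the class $\mathcal P_{\exp}$ of sub-Poissonian states used in \cite{KP}.

\begin{definition}
A configuration $\gamma$ is \emph{thick} if there is $\theta>0$ such that, for every axis-parallel cube $\Lambda$,
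\[
\liminf_{\ell\to\infty}\ \ell^{-d}\,\#\{\text{cells }Q\subset\ell\Lambda:\ \gamma(Q)>0\}\ge\theta|\Lambda|.
\]
A state is thick if almost every configuration is thick.
\end{definition}

By the ergodic theorem, every translation invariant state that does not charge the empty configuration is thick.

Fix $R\ge1$. The letters $c,C$ denote positive constants whose values may change. For a function $f$ on $\R^d$ and $m\ge1$, we write
\[
f^\sharp(z)=\sup_{|y|\le R}|f(z+y)-f(z)|,\qquad f^{[m]}(z)=\sup_y|f(y)|e^{-|z-y|/m}.
\]
Joining $z$ to $y$ by steps of length $R$ gives $f^{[m]}(z)\le|f(z)|+C\sum_Qe^{-\mathrm{dist}(z,Q)/m}\sup_Qf^\sharp$. Hence
\begin{equation}\label{env}
\|f^{[m]}\|_*\le\|f\|_*+Cm^d\|f^\sharp\|_*.
\end{equation}

Let $j\ge0$ be integrable and supported in $B_R$, with $\int j>0$. Put
\begin{gather*}
v=\int zj(z)\,dz,\qquad \Sigma=\int z\otimes z\,j(z)\,dz,\qquad \cD=\tfrac12\sum_{i,k}\Sigma_{ik}\partial_i\partial_k,\\
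Af(x)=\int j(z)\big[f(x+z)-f(x)-z\cdot\nabla f(x)\big]\,dz .
\end{gather*}
Let $\xi_t$ be the centered walk generated by $A$ and started at $0$, and let $P_t$ be its semigroup. On functions of several points, $A$ and $P_t$ refer to independent walks. Let $p_t$ be the centered Gaussian density with covariance $t\Sigma$. We need the following standard estimates.

\begin{lemma}\label{walk}
\textup{(a)} One has $\|P_tf\|_*\le C\|f\|_*$ and $\|P_tf\|_\infty\le C(1+t)^{-d/2}\|f\|_*$. Both bounds hold for $(P_tf)^\sharp$ with the extra factor $(1+t)^{-1/2}$.

\textup{(b)} $\PP(\xi_t\in B_1(x))\le C(1+t)^{-d/2}\exp(-|x|/\sqrt{1+t})$.

\textup{(c)} As $t\to\infty$, uniformly over $|f|\le\one_{B_R}$, the function $P_tf-p_t\int f$ is $o(1)$ in $\|\cdot\|_*$ and $o(t^{-d/2})$ in $\|\cdot\|_\infty$.
\end{lemma}

\begin{proof}
The function $j*j$ dominates a multiple of a translate of $\psi=\psi_1^{\otimes d}$, where $\psi_1$ is a smooth, even, unimodal density of compact support. Apart from a measure of mass $Ce^{-ct}$, the law of $\xi_t$ is therefore the convolution of $\psi^{*k}$, $k=\lceil ct\rceil$, with a sub-probability measure. Since $\psi_1^{*k}$ is even and unimodal, $\|(\psi_1^{*k})'\|_1=2\psi_1^{*k}(0)\le Ck^{-1/2}$. Splitting the convolution into blocks, we get $\|\partial^\alpha\psi^{*k}\|_1\le C_\alpha k^{-|\alpha|/2}$ and $\|\partial^\alpha\psi^{*k}\|_\infty\le C_\alpha k^{-(d+|\alpha|)/2}$. Together with $\|F\|_*\le C\sum_{|\alpha|\le d}\|\partial^\alpha F\|_1$, this proves (a). The same derivative bounds upgrade the central limit theorem to (c). For (b), one of the increments over the two halves of $[0,t]$ has length at least $(|x|-1)/2$. Use an exponential moment for this increment and (a) for the other.
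\end{proof}

In particular, there is $t_*$ such that
\begin{equation}\label{low}
\PP(\xi_t\in B_R(x))\ge ct^{-d/2},\qquad t\ge t_*,\quad |x|\le3\sqrt t .
\end{equation}
The difference of two independent walks has the jump kernel $\bar j(z)=j(z)+j(-z)$. Its generator and semigroup are denoted by $\bar A$ and $\bar P_t$. Lemma \ref{walk} applies to it, with $p_{2t}$ in place of $p_t$. Let $q=\bar j/\int\bar j$. Since $q*q$ is bounded below near the origin, for each $r_0>0$ there is $J$ such that
\begin{equation}\label{irr}
\sum_{k=0}^Jq^{*k}*\one_{B_{r_0}}\ge c\quad\text{on }B_{2R}.
\end{equation}
Finally, we set
\[
g(t)=1+\int_0^t(1+r)^{-d/2}dr,\qquad f_\ell(x)=\exp\big(-\sqrt{1+|x|^2/\ell^2}\big),\quad \ell\ge1.
\]
Then $|\nabla f_\ell|\le f_\ell/\ell$ and $|Af_\ell|\le Cf_\ell/\ell^2$. Hence $P_tf_\ell\asymp f_\ell$ for $t\le\ell^2$.

\section{The Results}\label{S3}

We consider the generator
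\begin{align}\label{L}
(LF)(\gamma)={}&\sum_{\{x,y\}\subset\gamma}\int\big[F(\gamma\setminus\{x,y\}\cup z)-F(\gamma)\big]\,c_1(x,y;dz|\gamma)\\
&+\sum_{x\in\gamma}\int\big[F(\gamma\setminus x\cup y)-F(\gamma)\big]\,j(y-x)\,b(x,y|\gamma)\,dy.\nonumber
\end{align}
The rates are measurable and translation invariant, and $j$ is as in Section \ref{S2}. Fix $r_0\in(0,R]$, and call two particles \emph{close} if their distance is at most $r_0$. We assume the following, with positive constants $a_*,a^*,b_*,b^*$.
\begin{itemize}
\item[(A1)] The measure $c_1(x,y;\cdot|\gamma)$ is symmetric in $x,y$, is carried by $B_R(x)\cap B_R(y)$, and depends on $\gamma$ only inside $B_R(x)\cup B_R(y)$. Its total mass is at most $a^*\one_{|x-y|\le R}$, and at least $a_*$ if $x$ and $y$ are close.
\item[(A2)] The factor $b(x,y|\gamma)\in[0,b^*]$ depends on $\gamma$ only inside $B_R(x)$. It equals $1$ if $x$ is alone in $B_R(x)$. It is at least $b_*$ if $B_R(x)$ contains no close pair.
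\end{itemize}
The model of \cite{KP} has $c_1(x,y;dz|\gamma)=c_1(x,y;z)dz$, $j(z)=c_2(-z)$ and $b=\prod_{u\in\gamma\setminus x}e^{-\phi(y-u)}$. It satisfies our assumptions if its kernels have finite range, $c_2\ne0$, and $\int c_1(x,y;z)dz$ is bounded below for small $|x-y|$. Merging at the midpoint, bounded attraction and hard cores of diameter at most $r_0$ are allowed as well.

We realize a finite system as follows. Label the particles by positive integers. Each label has a Poisson clock with marks $(z,y)$, $y\in[0,b^*]$, of intensity $j(z)\,dz\,dy$. At a ring, the particle jumps from $x$ to $x+z$ if $y\le b(x,x+z|\gamma)$. Each pair of labels has a clock of rate $a^*$, with independent uniform marks that decide whether and where the pair merges. The new particle keeps the smaller label. The \emph{lineage} of a particle is its path, continued through all its mergers. The joint law of the lineages does not depend on the labelling.

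Let $\tau$ be the merging time in the system that consists of two particles with initial difference $z$. Put $h_t(z)=\E_ze^{-\tau/t}$. For $d\ge3$, Lemma \ref{two} shows that
\[
\kappa=\lim_{t\to\infty}\frac1{2t}\int h_t(z)\,dz
\]
exists and lies in $(0,\infty)$. For $t\ge2$, define
\begin{equation}\label{rho}
\varrho(t)=\frac1{\sqrt{\pi\Sigma t}}\ \ (d=1),\qquad
\varrho(t)=\frac{\log t}{2\pi\sqrt{\det\Sigma}\;t}\ \ (d=2),\qquad
\varrho(t)=\frac1{\kappa t}\ \ (d\ge3).
\end{equation}
In all cases $\varrho(t)\asymp g(t)/t$.

\begin{theorem}\label{T1}
Let $\gamma_0$ have law $\mu_0\in\Pst$. As $n\to\infty$, the systems started from $\gamma_0\cap B_n$ almost surely stabilize on bounded sets of space and time. The laws $\mu_t$ of the limit satisfy $\mu_t(F)=\mu_0(F)+\int_0^t\mu_s(LF)ds$ for all $t\ge0$ and all bounded measurable local $F$. They are translation invariant if $\mu_0$ is. For each $n$ there is $C_n$, independent of $\mu_0$, such that
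\begin{equation}\label{univ}
\mu_t(S(f))\le C_n\big(g(t)/t\big)^n\|f\|_*,\qquad t\ge1,\quad f:(\R^d)^n\to[0,\infty).
\end{equation}
\end{theorem}

From now on, positions are measured in the frame moving with velocity $v$, and $\gamma_t$ is the configuration in this frame. For $d\ge2$, we set
\[
n_T=\varrho(T)T^{d/2},\qquad \nu^T_s=\frac1{n_T}\sum_{x\in\gamma_{sT}}\delta_{x/\sqrt T}.
\]
Note that $n_T\to\infty$ as $T\to\infty$.

\begin{theorem}\label{T2}
Let $d\ge2$.

\textup{(a)} Let the initial state in $\Pst$ be arbitrary, possibly depending on $T$. Every sequence $T\to\infty$ has a subsequence along which $(\nu_s^T)_{s>0}$ converges in finite-dimensional distributions to $(u(s,x)dx)_{s>0}$, where $u\ge0$ is almost surely a classical solution of
\begin{equation}\label{PDE}
\partial_su=\cD u-u^2\quad\text{on }(0,\infty)\times\R^d .
\end{equation}

\textup{(b)} Let $\mu_0\in\Pst$ be fixed and thick. Then $\nu^T_s\to s^{-1}dx$ in probability for each $s>0$. Moreover, $\varrho(T)^{1/d}\gamma_T$ converges in law to the Poisson state of unit intensity, and all its correlation measures converge vaguely to Lebesgue measures.
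\end{theorem}

For $d=1$, let $\cA_s(x)$, $x\in\R$, be the Arratia flow of coalescing Brownian motions with variance $\Sigma$ per unit time. We use the following known fact \cite{A79,NRS}. For $s>0$, the set $\cA_s(\R)$ is a point process of intensity $(\pi\Sigma s)^{-1/2}$, and it almost surely equals the image of any given countable dense set.

\begin{theorem}\label{T3}
Let $d=1$ and let $\mu_0\in\Pst$ be thick. Let $X^{T,x}$ be the lineage of an initial particle nearest to $\sqrt Tx$. Then, jointly in law for finitely many $x\in\R$ and $s>0$,
\[
\big(X^{T,x}_{rT}/\sqrt T\big)_{r\ge0}\to(\cA_r(x))_{r\ge0},\qquad \gamma_{sT}/\sqrt T\to\cA_s(\R).
\]
The paths converge locally uniformly. The configurations converge vaguely, together with all their correlation measures.
\end{theorem}

Taking the first correlation measure in these theorems, we obtain the following.

\begin{corollary}\label{Cor}
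Let $d\ge1$, and let $\mu_0\in\Pst$ be translation invariant with $\mu_0(\{\emptyset\})=0$. Then the density of $\mu_t$ is asymptotic to $\varrho(t)$ as $t\to\infty$.
\end{corollary}

We add three comments.

First, for $d\le2$ the limits depend neither on $c_1$ nor on $b$. For $d\ge3$ they do so only through the two-particle constant $\kappa$. In the model of \cite{KP} with even $\phi$, and with $a(z)=\int c_1(z,0;y)dy$, we will see that
\begin{equation}\label{kap}
2\kappa=\int a(z)e^{-\phi(z)}\PP_z(\tau=\infty)\,dz<\int a(z)\,dz .
\end{equation}
The mean-field rate equation $\rho'=-\frac12\rho^2\int a$ thus gives the wrong order of decay for $d\le2$, and the wrong constant for $d\ge3$.

Second, for that model and $\mu_0\in\mathcal P_{\exp}$, our $\mu_t$ continues the evolution of \cite[Theorem 3.3]{KP}. Indeed, for a system with boundedly many particles the hierarchy of correlation functions is finite and has a bounded generator, so the two constructions agree. The truncation of the initial state is removed by dominated convergence and the predual evolution of \cite[Lemma 5.1]{KP}.

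Third, \cite{KP} also allows integrable kernels of infinite range. These are not covered here.

\section{Proof of Theorem \ref{T1}}\label{S4}

Until subsection \ref{inf}, the system is finite and all constants are independent of its initial configuration. We write $\cL$ for the generator in the moving frame. The additional transport term moves all particles together, so it does not act on functions of their differences. We write $S_t(f)$ for the value of $S(f)$ at $\gamma_t$.

Let $N(x)$ and $N_0(x)$ be the numbers of other particles within distance $R$ and $r_0$ of the particle $x$. Such functions are extended to tuples by summation, for instance $N(\bx)=\sum_iN(x_i)$.

Let $X^i$ be the position of label $i$. Its \emph{free walk} $\xi^i$ starts at the same point and performs all the jumps of its clock that have mark $y\le1$. The free walks are independent and have generator $A$. They can be restarted from the actual positions at any given time. A \emph{disturbance} of a living label is either a merger in which it takes part, or a ring of its jump clock while $N(X^i)\ge1$. Disturbances occur at rate at most $CN(X^i)$. The difference $X^i-\xi^i$ changes only at disturbances, and then by at most $R$.

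\subsection{A Lyapunov function}

\begin{lemma}\label{lyap}
For each $n$ there are $\eps=\eps_n>0$ and $c>0$ with the following property. Let $f(t,\bx)$ be a positive bounded $C^1$ function of time and $n$ points, with $|\nabla_{x_i}f|\le\eps f$ and $|\partial_tf|\le f$. Then there is an observable $\Phi_f$ such that $\frac12S(f)\le\Phi_f\le S(f)$ and
\[
(\partial_t+\cL)\Phi_f\le S\big((\partial_t+A)f\big)-c\,S(fN).
\]
\end{lemma}

\begin{proof}
We take $\eps\le1/(4R)$. The constants below do not depend on $\eps$.

\emph{Step 1: the sum $S(f)$.} Only particles with $N\ge1$ have modified jump rates, and a jump changes $f$ by at most $C\eps f$. A merger of $x,y$ into $z$ destroys all tuples containing $x$ or $y$, and creates those containing $z$. To each created tuple correspond two destroyed ones, obtained by replacing $z$ with $x$ or with $y$. So the created weight is at most $e^{\eps R}/2\le3/4$ times the destroyed weight. A tuple is destroyed at rate at least $a_*N_0(\bx)/2$. Therefore
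\begin{equation}\label{s1}
\cL S(f)\le S(Af)+C\eps S(fN)-cS(fN_0).
\end{equation}

\emph{Step 2: the corrector.} With $J$ from \eqref{irr} and $\vartheta\in(0,1/2]$ to be chosen, put
\[
w=\sum_{k=0}^J\vartheta^kq^{*k}*\one_{B_{r_0}},\qquad V(x)=\max_{y\in\gamma\setminus x}w(x-y),
\]
where an empty maximum is $0$. Then $w\le2$, and $w$ is bounded below on $B_R$. It vanishes outside $B_{R_1}$, $R_1=r_0+JR$. Moreover,
\begin{equation}\label{steep}
q*w\ge w/\vartheta\quad\text{outside }B_{r_0}.
\end{equation}
Let $R_2=R_1+R$. Put $U(x)=\gamma(B_{R_2}(x))$ if this ball contains a close pair, and $U(x)=0$ otherwise. In the latter case the ball contains at most $n_0$ particles, where $n_0$ does not depend on $\vartheta$. Consequently
\begin{equation}\label{NVU}
N\le C_\vartheta V+U.
\end{equation}

Fix $\bx$ and $i$. Follow the term $f(\bx)V(x_i)$ along the motion, and set it to zero when a member of $\bx$ merges. We claim that, for small $\vartheta$,
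\begin{equation}\label{term}
\text{the drift of }f(\bx)V(x_i)\text{ is at least }f(\bx)\big(V(x_i)-CU(\bx)\big).
\end{equation}
This is clear if $V(x_i)=0$. Otherwise let $y$ attain the maximum. An event that involves none of $x_1,\dots,x_n,y$ cannot decrease the term. The remaining events have total rate at most $C(1+U(\bx))$. Together with $\partial_t$ and the transport term, they cause a loss of at most $C_0(1+U(\bx))fV(x_i)$, with $C_0$ independent of $\vartheta$. As $V(x_i)\le2$, this proves \eqref{term} when $U(x_i)>0$.

If $U(x_i)=0$, then $x_i$ and $y$ are not close, and both jump with $b\ge b_*$. By \eqref{steep}, the values of the term after these jumps contribute at least
\[
\tfrac12b_*f(\bx)\,(\bar j*w)(x_i-y)\ge c_0\vartheta^{-1}f(\bx)V(x_i),
\]
with $c_0$ independent of $\vartheta$. We fix $\vartheta$ so that $c_0/\vartheta\ge C_0+1$, and \eqref{term} follows. Newly created tuples only increase $S(fV)$. Hence
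\begin{equation}\label{s2}
(\partial_t+\cL)S(fV)\ge S(fV)-CS(fU).
\end{equation}

\emph{Step 3: crowded places.} We show that
\begin{equation}\label{s3}
S(fU)\le CS(fN_0).
\end{equation}
Fix $i$ and all members of $\bx$ other than $x_i$. Let $Q$ be a cell that contains an admissible choice $x^*$ of $x_i$ with $U(x^*)>0$. Let $Q'$ be the $R_2$-neighbourhood of $Q$. It contains a close pair, so the pigeonhole principle gives
\[
\sum_{x_i\in Q}U(x_i)\le\gamma(Q')^2\le C\sum_{y\in\gamma\cap Q'}N_0(y).
\]
If $y$ is not one of the fixed members, then $N_0(y)$ is at most $N_0(\bx)$ evaluated at $x_i=y$. The fixed members together contribute at most $N_0(\bx)$ evaluated at $x_i=x^*$. The values of $f$ on all these tuples are comparable. Thus $\sum_{x_i\in Q}f(\bx)U(x_i)\le C\sum_{x_i\in Q'}f(\bx)N_0(\bx)$. Summing over $Q$, over the fixed members and over $i$ gives \eqref{s3}.

Now set $\Phi_f=S(f)-\delta S(fV)$ with $\delta\le1/(4n)$. By \eqref{NVU} and \eqref{s3}, $S(fN)\le CS(fV)+CS(fN_0)$. Hence \eqref{s1} and \eqref{s2} give
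\[
(\partial_t+\cL)\Phi_f\le S((\partial_t+A)f)-(\delta-C\eps)S(fV)-(c-C\delta-C\eps)S(fN_0).
\]
It remains to choose first $\delta$ and then $\eps$ small.
\end{proof}

We may assume that $\eps_n$ decreases in $n$. We may also assume that $|\nabla_{x_i}f|\le\eps_nf$ implies $|Af|\le f$, so that the lemma applies to $f(r)=P_{t-r}F$ whenever it applies to $F$. By Dynkin's formula,
\begin{equation}\label{int}
\E S_t(f)+c\int_s^t\E S_r(fN)\,dr\le2\E S_s(f)+2\int_s^t\E S_r\big((\partial_r+A)f\big)\,dr .
\end{equation}
For $f=f_K^{\otimes n}$ with $K\ge1/\eps_n$, we also see that
\begin{equation}\label{super}
e^{-Ct/K^2}\Phi_f(\gamma_t)+c\int_0^te^{-Cr/K^2}S_r(fN)\,dr\quad\text{is a supermartingale.}
\end{equation}

\subsection{The first moment}

The next proof adapts the pairing argument of Bramson and Griffeath \cite{BG}.

\begin{lemma}\label{first}
If $K\ge1/\eps_1$ and $0<t\le K^2$, then $\E S_t(f_K)\le CK^dg(t)/t$.
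\end{lemma}

\begin{proof}
Let $f=f_K$ and $y(t)=K^{-d}e^{-Ct/K^2}\E\Phi_f(\gamma_t)$. On $[0,K^2]$ this function is comparable to $K^{-d}\E S_t(f)$, and $y'\le-cK^{-d}\E S_t(fN)$. Partition space into cubes of diameter $R$. The Cauchy--Schwarz inequality gives $S(fN)\ge cK^{-d}S(f)^2-CS(f)$. So $y'\le-cy^2+Cy$, and $y(t)\le C/t$ for $t\le1$.

Next, let $\ell\ge\ell_0:=1+\sqrt{2t_*}$ and $t+\ell^2\le K^2$. At time $t$, partition space into cubes of diameter $\ell$ and pair off the particles in each cube. The unpaired ones have total $f$-weight at most $CK^d\ell^{-d}$. For one pair, starting at $x$ and $x'$, restart the free walks $\xi,\xi'$ and put
\[
Z=\int_0^{\ell^2}f(\xi_r)\one_{|\xi_r-\xi'_r|\le R}\,dr.
\]
By \eqref{low}, $\E Z\ge c\ell^{2-d}f(x)$. Let $\sigma$ be the first disturbance of either label. Before $\sigma$ the two particles follow their free walks, so the integrand is at most $fN$ at the first particle. By Lemma \ref{walk}(a), the part of $Z$ after $\sigma$ has conditional mean at most $Cg(\ell^2)\min\{f(\xi_\sigma),f(\xi'_\sigma)\}$. Disturbances have rate at most $CN$. Thus
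\[
c\ell^{2-d}f(x)\le Cg(\ell^2)\,\E\int_0^{\sigma\wedge\ell^2}\big[(fN)(\xi_r)+(fN)(\xi'_r)\big]dr.
\]
Summing over the pairs, we obtain
\[
y(t)-y(t+\ell^2)\ge\frac{c\,\ell^{2-d}}{g(\ell^2)}\big(y(t)-C_1\ell^{-d}\big).
\]
Since $\ell^{d-2}g(\ell^2)\ge c$, the function $y$ passes from $2^{d+1}C_1\ell^{-d}$ to $2C_1\ell^{-d}$ within time $C\ell^dg(\ell^2)$. Enlarge $C_1$ so that $y(1)\le C_1\ell_0^{-d}$, and apply this to $\ell=2^k\ell_0$ in succession. The times grow geometrically, so $y(t)\le C\ell^{-d}$ once $t\ge C\ell^dg(\ell^2)$. The largest such $\ell$ gives $y(t)\le Cg(t)/t$. If there is no such $\ell$, then $t$ is bounded and the first paragraph suffices.
\end{proof}

\subsection{Higher moments}

We now prove \eqref{univ} for finite systems. Let $t\ge1/2$, $\eps=\eps_{2n+2}$ and $K=4\sqrt t/\eps$. Put $Z_r=S_r(f_K)$ and $\bar n=K^dg(t)/t$. Note that $\bar n\ge c$.

Fix an integer $k\ge1$. Lemma \ref{first} is uniform in the initial configuration, so the conditional mean of $Z_{r+t/k}$ given the past up to time $r$ is at most $C_2k\bar n$. With probability at least $1-2^{-k}$, we therefore have $Z_r\le2C_2k\bar n$ at one of the times $r=t/k,2t/k,\dots,t$. Apply \eqref{super} from the first such time, and use $Z^p\le C_p\sum_{i\le p}S(f_K^{\otimes i})$ with $p=2n+2$. This gives
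\[
\PP(Z_t>k^2\bar n)\le2^{-k}+Ck^{-2n-2},\qquad\text{and hence}\qquad\E Z_t^n\le C\bar n^n.
\]
Let $\psi_i=f_{1/\eps}(\cdot-y_i)$, with arbitrary $y_i$. By Lemma \ref{walk}(b), $P_t\psi_i\le Ct^{-d/2}f_K(\cdot-y_i)$. Then \eqref{int} and H\"older's inequality yield
\[
\E S_{2t}(\psi_1\otimes\dots\otimes\psi_n)\le2\E\prod_iS_t(P_t\psi_i)\le C(g(t)/t)^n.
\]
This proves \eqref{univ} for indicators of products of cells, and thus for all $f\ge0$.

\subsection{The infinite system}\label{inf}

In this subsection we use the original frame. Let $\mu_0\in\Pst$, and start from $\gamma_0\cap\Lambda$ with $\Lambda$ bounded. Apply the maximal inequality to \eqref{super} on unit time intervals. At time $0$ use the definition of $\Pst$, and at later integer times use \eqref{univ}. Uniformly in $\Lambda$, in the integer $k\ge0$ and in the cell $Q$, we get
\begin{equation}\label{max}
\PP\Big(\sup_{k\le t\le k+1}\gamma_t(Q)>m\Big)\le C_pm^{-p}\quad\text{for all }p.
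\end{equation}

Take two bounded sets containing $B_n$, and run the two systems with the same labels and clocks up to time $n^{1/3}$. Stop when a cell meeting $B_n$ holds more than $n^{1/4}$ particles in either system. By \eqref{max}, this happens with probability $O(n^{-p})$ for all $p$.

Partition space into cubes of side $4R$. Call a cube spoiled once the two labelled configurations have differed in it. By (A1) and (A2), a cube inside $B_n$ can become spoiled only through an event near it, and only after an adjacent cube has been spoiled. Away from the boundary of $B_n$, such events have rate at most $Cn^{1/2}$ per cube before we stop. A discrepancy in $B_{n/2}$ thus requires a chain of $k=\lfloor cn\rfloor$ adjacent cubes spoiled in succession. This has probability at most
\[
Cn^d\,3^{dk}\,(Cn^{5/6})^k/k!\,.
\]
So the systems agree in $B_{n/2}$ up to time $n^{1/3}$, except with probability $O(n^{-p})$. A lineage in $B_n$ moves at rate at most $Cn^{1/4}$. With the same probability, the lineages started in $B_{n/4}$ therefore remain in $B_{n/2}$.

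The Borel--Cantelli lemma now gives the stabilization of the configurations and of the lineages. The limit does not depend on the exhausting sequence of sets, so translation invariance is preserved. For bounded local $F$, we have $|LF|\le C\gamma(B)^2$ for some ball $B$. By \eqref{max}, the equation for $\mu_t$ passes to the limit. So does \eqref{univ}, by Fatou's lemma. Theorem \ref{T1} is proved. \qed

\medskip
We say that an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(T^{-p})$ for all $p$. When studying a fixed $\mu_0$ up to times of order $T$, we may and will replace $\gamma_0$ by $\gamma_0\cap B_{T^4}$. W.o.p.\ this system has polynomially many labels and stays in a ball of polynomial radius. So we may take union bounds over labels and cells. In particular, \eqref{max} shows that, for $\alpha>0$ and $0<\beta\le1$,
\begin{equation}\label{early}
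\text{w.o.p.\ no label is disturbed more than $T^{\alpha+\beta}$ times before time $T^\beta$.}
\end{equation}
All such estimates are uniform in the labelling.

\section{Proof of Theorem \ref{T2}}\label{S5}

Here $d\ge2$. In subsections \ref{ss1} and \ref{ss2} we estimate the two-particle function $h_t$ and the frequency of encounters. Part (a) is proved in subsection \ref{ss3}. In subsection \ref{ss4} we bound the density from below, and in subsection \ref{ss5} we deduce part (b).

\subsection{The two-particle problem}\label{ss1}

The difference of an isolated pair is a jump process with a bounded generator $A_2$, killed at the merging rate $a(z)$. Outside $B_R$ we have $A_2=\bar A$ and $a=0$. The function $h_t$ is even and solves
\begin{equation}\label{cell}
A_2h_t+a(1-h_t)=h_t/t.
\end{equation}
Outside $B_{r_0}$ the jump kernel of $A_2$ dominates $b_*\bar j$. So \eqref{irr} and (A1) give
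\begin{equation}\label{hit}
\PP_z(\tau\le1)\ge c_*>0,\qquad z\in B_{2R}.
\end{equation}

\begin{lemma}\label{two}
For $d\ge3$, the limit $\kappa$ exists and is positive. For $d\ge2$ and large $t$,
\begin{equation}\label{hn}
\|h_t\|_*\le\frac{Ct}{g(t)},\qquad\|h_t^\sharp\|_*\le\frac{C\sqrt t}{g(t)},\qquad\|(h_t^\sharp)^2\|_*\le\frac C{g(t)}.
\end{equation}
Moreover, for $\eta\in(0,1)$,
\begin{equation}\label{hl}
\limsup_{t\to\infty}\Big\|\tfrac12\varrho(t)h_t-\int_\eta^\infty e^{-r}p_{2rt}\,dr\Big\|_*\le C\eta.
\end{equation}
\end{lemma}

\begin{proof}
Set $e_t=(A_2-\bar A)h_t+a(1-h_t)$ and $m_t=\sup_{B_{2R}}(1-h_t)$. Then $|e_t|\le Cm_t\one_{B_R}$, and \eqref{cell} gives
\begin{equation}\label{res}
h_t=\int_0^\infty e^{-r/t}\bar P_re_t\,dr,\qquad\int h_t=t\int e_t.
\end{equation}
Let $G=\int_0^\infty e^{-r/t}\bar P_r\one_{B_R}dr$. By Lemma \ref{walk}, $M:=\sup_{B_R}G\asymp g(t)$ and $\|G^\sharp\|_\infty\le C$. If $\sigma$ is the hitting time of $B_R$, the strong Markov property gives
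\begin{equation}\label{sig}
\E_ze^{-\sigma/t}\ge G(z)/M\ge1-C(1+|z|)/g(t).
\end{equation}
Start from $z\in B_{2R}$ and wait for one unit of time. If the pair has not merged, wait until its difference is in $B_R$. By \eqref{hit} and \eqref{sig}, $m_t\le1/t+C/g(t)+(1-c_*)m_t$. Hence $|e_t|\le C\one_{B_R}/g(t)$.

The first two bounds in \eqref{hn} now follow from \eqref{res} and Lemma \ref{walk}(a). For the third, use the supremum norm for the factor with the larger time:
\[
\|(h_t^\sharp)^2\|_*\le\frac C{g(t)^2}\int_0^\infty e^{-r/t}(1+r)^{-(d+1)/2}\int_0^r(1+r')^{-1/2}dr'\,dr\le\frac C{g(t)}.
\]

Let $d\ge3$. Since $h_t$ increases in $t$, the functions $e_t$ converge boundedly, and $2\kappa=\lim\int e_t$ exists. By \eqref{hit} and \eqref{sig}, $h_t\ge cG$. As $\int G=t|B_R|$, we get $\kappa>0$.

Let $d=2$. Then $h_t(0)\to1$, because $m_t\to0$. On the other hand, \eqref{res} and Lemma \ref{walk}(c) give
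\[
h_t(0)=\frac{\log t}{4\pi\sqrt{\det\Sigma}}\int e_t+o(1).
\]

In both cases, $\frac12t\varrho(t)e_t$ is uniformly bounded and its integral tends to $1$. Now \eqref{hl} follows from \eqref{res}, by Lemma \ref{walk}(a) for $r\le\eta t$ and Lemma \ref{walk}(c) for $r>\eta t$.
\end{proof}

In the model of \cite{KP} with even $\phi$, the measure $e^{-\phi(z)}dz$ is reversible for $A_2$. Integrating \eqref{cell} against it and letting $t\to\infty$ gives \eqref{kap}.

\subsection{Depletion of nearby pairs}\label{ss2}

For $d=2$, encounters are rarer than \eqref{univ} suggests, by a logarithmic factor. We call a positive integrable function $W$ \emph{$m$-slow} if $\log W$ is $(2/m)$-Lipschitz in each variable.

\begin{lemma}\label{gain}
Let $n\in\{1,2\}$, let $m$ be large and $t\ge2$. If $W$ is $m$-slow on $(\R^d)^n$, then
\[
\int_t^{t+m^2}\E S_r\big(W(\bx)\one_{|x_{n+1}-x_1|\le R}\big)\,dr\le\frac{Cm^2\varrho(t)^{n+1}}{g(m^2)}\int W .
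\]
\end{lemma}

\begin{proof}
Mollifying $W$ changes it by a bounded factor, so we may take it smooth. Let $F=W(\bx)f_{2/\eps}(x_{n+1}-x_1)$ with $\eps=\eps_{n+1}$, and let $f=\int_0^{m^2}P_rF\,dr$. Lemma \ref{lyap} applies to $f$, and $Af\le P_{m^2}F$. By \eqref{int} and \eqref{univ},
\[
\int_t^{t+m^2}\E S_r(fN)\,dr\le Cm^2\varrho(t)^{n+1}\int W.
\]
If $|x_{n+1}-x_1|\le R$, then $N\ge1$. In this case \eqref{low} gives $P_rF\ge cr^{-d/2}W(\bx)$ for $C\le r\le m^2$. Hence $f\ge cg(m^2)W(\bx)$, and the claim follows.
\end{proof}

In the rest of this section we take $m=T^{1/(4d)}$. Then $g(m^2)\asymp g(T)$. We apply the lemma to longer time intervals by cutting them into pieces of length $m^2$.

\subsection{The macroscopic equation}\label{ss3}

We prove part (a). By subsection \ref{inf}, we may assume that the system is finite for each $T$. We add a pair term to the empirical measure, as Hammond and Rezakhanlou \cite{HR2,HR} do in the kinetic limit.

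Fix $\eta\in(0,1)$ and $\varphi\in C_c^\infty((0,\infty)\times\R^d)$. Write $\varphi_T(t,x)=\varphi(t/T,x/\sqrt T)$, and put
\[
h=h_{\eta T},\qquad H(x,y)=\varphi_T(t,x)h(x-y),\qquad Y=S(\varphi_T)-\tfrac12S(H).
\]
We abbreviate $\chi=f_{\sqrt T}$, $\tilde h=h^{[m]}$, $g=g(T)$ and $\varrho=\varrho(T)\asymp g/T$. Time integrals are taken over an interval $[s_1T,s_2T]$, $s_1>0$, that contains the time support of $\varphi_T$. The constants below do not depend on $\eta$, provided $T$ is large depending on $\eta$. By \eqref{env} and \eqref{hn}, $\|\tilde h\|_*\le C\eta T/g$. By \eqref{hit}, $\tilde h\ge c$ on $B_R$.

\emph{The drift.} We claim that
\begin{equation}\label{drift}
(\partial_t+\cL)Y=\frac1TS\big(((\partial_s+\cD)\varphi)_T\big)-\frac{S(H)}{2\eta T}+O(E_1+E_2+E_3),
\end{equation}
where, with sums over distinct particles,
\begin{align*}
E_1&=T^{-3/2}S(\chi)+T^{-1/2}S(\chi N),\\
E_2&=\sum_{x,y}\chi(x)\big(T^{-1}h+T^{-1/2}h^\sharp\big)(x-y),\\
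E_3&=\sum_{x,y,z}\chi(x)\tilde h(x-y)\big(\one_{|z-x|\le R}+\one_{|z-y|\le R}\big).
\end{align*}
Indeed, $\partial_t$ and the motion of particles in $S(\varphi_T)$ give the first term of \eqref{drift}, up to $O(E_1)$. A merger of $x$ and $y$ changes $S(\varphi_T)$ by $-\varphi_T(x)+O(T^{-1/2}\chi(x))$. Now give each ordered pair $(x,y)$ the rates it would have if it were isolated. Its merger and its motion then contribute
\[
-\tfrac12\varphi_T(x)\,[a+A_2h-ah](x-y)=-\frac{H(x,y)}{2\eta T},
\]
by \eqref{cell}. The additional terms in which $\varphi_T$ varies are bounded by $E_1+E_2$. The true rates differ from the isolated ones only if a third particle is within distance $R$ of $x$ or $y$. This difference, and the mergers with third particles, are bounded by $E_3$. This proves \eqref{drift}.

Use \eqref{univ} and \eqref{hn} for $E_1$ and $E_2$. For $E_3$, use Lemma \ref{gain} with $W=\chi(x)\tilde h(x-y)$ and with its transpose. We obtain
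\begin{gather*}
\E\int E_1\,dt\le C(T^{-1/2}+\varrho\sqrt T)n_T=o(n_T),\qquad
\E\int E_2\,dt\le CT\varrho\,n_T\frac{\sqrt\eta}{g}\le C\sqrt\eta\,n_T,\\
\E\int E_3\,dt\le CT\varrho^2n_T\frac{\|\tilde h\|_*}{g}\le C\eta\,n_T .
\end{gather*}

\emph{The martingale.} Let $h'=h^\sharp+T^{-1/2}h$. A jump of $x$ changes $Y$ by at most
\[
CT^{-1/2}\chi(x)+C\sum_{y\ne x}(\chi(x)+\chi(y))h'(x-y).
\]
By \eqref{univ} and \eqref{hn}, jumps contribute to the mean quadratic variation at most
\[
Cn_T\big(1+T\varrho\|(h')^2\|_*+T\varrho^2\|h'\|_*^2\big)\le Cn_T.
\]
A merger of $x$ and $z$ changes $Y$ by at most $C\chi(x)+C\sum_{y\ne x,z}(\chi(x)+\chi(y))\tilde h(x-y)$. Lemma \ref{gain} gives $\E\int S_t(\chi N)dt\le Cn_T$. Since $\tilde h\le1$, mergers contribute at most
\[
Cn_T\big(1+T\varrho^2\|\tilde h\|_*+T\varrho^3\|\tilde h\|_*^2\big)\le Cn_T(1+\eta g)\le Cn_T+C\eta n_T^2 .
\]

\emph{The limit.} Let $\omega_\eta=\int_\eta^\infty e^{-r}p_{2r\eta}\,dr$. This function is bounded and continuous, and it is an approximate identity as $\eta\to0$. The observable $Y$ vanishes at both ends of the time interval. Divide Dynkin's formula by $n_T$, and use \eqref{hl} together with $\varrho(\eta T)\sim\varrho/\eta$. The diagonal terms are $O(1/n_T)$ for fixed $\eta$. We arrive at
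\begin{equation}\label{weak}
\limsup_{T\to\infty}\E\Big|\int\Big[\nu^T_s\big((\partial_s+\cD)\varphi\big)-\iint\varphi(s,x)\omega_\eta(x-y)\nu^T_s(dx)\nu^T_s(dy)\Big]ds\Big|\le C\sqrt\eta.
\end{equation}

Let $\psi\in C_c^\infty(\R^d)$. The drift of $S(\psi(\cdot/\sqrt T))$ and the rate of its quadratic variation are both at most $CT^{-1}S(\chi)+CS(\chi N)$. So Lemma \ref{gain} gives
\begin{equation}\label{cont}
\E|\nu^T_s(\psi)-\nu^T_{s'}(\psi)|\le C|s-s'|+o(1),
\end{equation}
uniformly for $s,s'$ in compact subsets of $(0,\infty)$. By \eqref{univ}, a subsequence converges jointly at all rational times. By \eqref{cont}, it then converges in finite-dimensional distributions to a stochastically continuous process $\nu_s$. Again by \eqref{univ}, $\E|\nu_s(\psi)|^n\le C_ns^{-n}\|\psi\|_1^n$. Hence $\nu_s=u(s,x)dx$ with $\E u(s,x)^n\le C_ns^{-n}$ almost everywhere.

The moment bounds and \eqref{cont} allow us to approximate the time integral in \eqref{weak} by Riemann sums, uniformly in large $T$. Thus \eqref{weak} holds for $\nu$. Let $\eta\to0$, for a countable dense family of functions $\varphi$. We find that $u$ is almost surely a distributional solution of \eqref{PDE}. It lies in $L^n_{\rm loc}$ for all $n$, so it is smooth by interior parabolic regularity. This proves part (a).

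\subsection{Lineages}\label{ss4}

Now $\mu_0\in\Pst$ is fixed. We first show that each lineage stays very near a free walk.

\begin{lemma}\label{dev}
Let $\alpha\in(0,1)$ and $s>0$. W.o.p.\ no label is disturbed more than $T^\alpha$ times before time $sT$.
\end{lemma}

\begin{proof}
We use $V$, $U$ and $R_2$ from the proof of Lemma \ref{lyap}, with $n=1$. Say that a merger is \emph{near} the label $i$ if one of its participants lies in $B_{R_2}(X^i)$. Such mergers occur at rate at least $cU(X^i)$. So, from any configuration, the first of them occurs at a time $\sigma$ with $\E\int_0^\sigma U(X^i)dr\le C$. Then \eqref{term} with $f=1$, and $V\le2$, give $\E\int_0^\sigma V(X^i)dr\le C$. By \eqref{NVU}, the mean number of disturbances of $i$ up to time $\sigma$ is bounded, uniformly in the configuration. By the strong Markov property,
\begin{equation}\label{gap}
\begin{gathered}
\text{the number of disturbances of $i$ between successive mergers}\\
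\text{near $i$ has a uniform exponential tail.}
\end{gathered}
\end{equation}

Let $D=T^{\alpha/(2d+4)}$. Times before $D^{d+2}=T^{\alpha/2}$ are covered by \eqref{early}. Cover the remaining times by at most $CD^{d+1}\log T$ windows $[t,t+tD^{-d-1}]$. It suffices to show that w.o.p.\ each label has fewer than $D$ disturbances in a given window.

Restart the free walks at time $t$, and measure time from $t$. By \eqref{univ}, w.o.p.\ each ball of radius $\ell\ge1$ initially contains at most $D^{0.1}(1+\varrho(t)\ell^d)$ particles. Consider the grid of times $r\in\{0,D^{3/2},2D^{3/2},\dots\}$ within the window. W.o.p.\ no free walk moves by more than $D$ between consecutive grid times. Call $k\ne i$ a \emph{visitor} of $i$ if $|\xi^k_r-\xi^i_r|\le(2R+3)D$ at some grid time.

Condition on the initial configuration and on $\xi^i$. By Lemma \ref{walk}(b), the last inequality holds at time $r$ with probability at most $C(D/\ell)^de^{-c|\xi_0^k-\xi^i_r|/\ell}$, where $\ell=D+\sqrt r$. The mean number of visitors is therefore at most
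\[
CD^{0.1}\sum_r\Big[\varrho(t)D^d+(1+r/D^2)^{-d/2}\Big]\le CD^{0.6}\log T.
\]
Here we used $d\ge2$ and $t\varrho(t)\le C\log T$. Different labels are visitors independently. So w.o.p.\ each label has at most $D^{0.7}$ visitors.

Suppose that $i$ is the first label to collect at least $D$ disturbances in the window. Until then, all living labels are within $R(D+1)$ of their free walks. So each merger near $i$ removes either $i$ or one of its visitors, and there are at most $D^{0.7}+1$ such mergers. By \eqref{gap}, w.o.p.\ the label $i$ then has at most $(D^{0.7}+2)D^{0.1}<D$ disturbances. This is a contradiction.
\end{proof}

\begin{lemma}\label{lower}
Let $\mu_0$ be thick. For each $\delta>0$ there is $K$ such that, for all $s>0$ and $x\in\R^d$,
\[
\liminf_{T\to\infty}\PP\Big(\nu^T_s\big(B_{K\sqrt s}(x)\big)\ge K^{-1}s^{d/2-1}\Big)\ge1-\delta.
\]
\end{lemma}

\begin{proof}
Put $t=sT$. Below, $T$ is large depending on $s$ and $x$, while the constants do not depend on them. Mark one initial particle in each occupied cell contained in $\sqrt Tx+[0,\sqrt t]^d$. Let $I$ be the set of marks. Then $|I|\le t^{d/2}$. By thickness there is $\theta>0$, depending only on $\delta$ and $\mu_0$, such that $\liminf\PP(|I|\ge\theta t^{d/2})\ge1-\delta/2$.

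In this proof $X^i$ denotes the lineage of $i\in I$. Let $M_i(r)$ be the number of marks carried by its particle at time $r$. Put $\alpha=1/(100d)$ and $D=T^\alpha$.

\emph{A rough bound.} Given two marks $i,k$, give them the labels $1,2$. By Lemma \ref{dev}, w.o.p.\ both lineages stay within $RD$ of two independent free walks until they merge. If they merge by time $r$, then w.o.p.\ these walks are within $CD$ of each other at an integer time not exceeding $r$. There is at most one mark in each cell, so summing over $k$ and $i$ gives
\begin{equation}\label{rough}
\E\sum_{i\in I}M_i(r)\le Ct^{d/2}rD^d,\qquad1\le r\le t.
\end{equation}
Let $\zeta_i$ be the first time at which $M_i>T^{1.1}$, or at which some marked lineage leaves $B_{T^{1/2+\alpha}}$. By Lemma \ref{dev} and \eqref{rough},
\begin{equation}\label{zeta}
\E\,\#\{i\in I:\zeta_i\le t\}=o(t^{d/2}).
\end{equation}

\emph{Removing the factor $D^d$.} Let $H_{ik}(r)=h_t(X^i_r-X^k_r)$ before the two lineages merge, and $H_{ik}(r)=1$ afterwards. Put $t_1=T^{0.95}$. The same comparison with free walks, together with \eqref{rough}, \eqref{env} and \eqref{hn}, gives
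\[
\E\sum_{i,k}H_{ik}(t_1)\le Ct^{d/2}\big(t_1D^d+\|h_t^{[D]}\|_*\big)\le Ct^{d/2}/\varrho(t).
\]
By \eqref{cell}, $e^{-r/t}H_{ik}(r)$ has zero drift while the two lineages are distinct and no third particle is within distance $R$ of either. After their merger its drift is negative. In the remaining case its drift is at most
\[
C\big(h_t^\sharp+\one_{B_R}\big)(X^i-X^k)\cdot\#\{\text{third particles in }B_R(X^i)\cup B_R(X^k)\}.
\]
Integrate this from $t_1$ to $t\wedge\zeta_i\wedge\zeta_k$ and sum over $i,k$. Each ordered pair of particles is counted at most $T^{2.2}$ times. By \eqref{univ} with $n=3$, the total has mean at most
\[
CT^{2.2}\,t\,\varrho(t_1)^3\big(\|h_t^\sharp\|_*+1\big)T^{d/2+d\alpha}\le T^{d/2+0.9}.
\]
If $\zeta_i>t$ and $k$ has merged with $i$ by time $t$, then $\zeta_k>t$ and $H_{ik}(t)=1$. Dynkin's formula thus gives
\begin{equation}\label{mass}
\E\sum_{i\in I}M_i(t)\one_{\zeta_i>t}\le Ct^{d/2}/\varrho(t).
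\end{equation}

\emph{Conclusion.} Call a mark bad if $M_i(t)>K'/\varrho(t)$ or $|X^i_t-X^i_0|>K'\sqrt t$. By \eqref{zeta}, \eqref{mass} and Lemma \ref{dev}, the mean number of bad marks is at most $(C/K'+o(1))t^{d/2}$. Choose $K'$ so large that, with probability at least $1-\delta/2$, fewer than $\theta t^{d/2}/2$ marks are bad. If also $|I|\ge\theta t^{d/2}$, the good marks are carried by at least $\theta t^{d/2}\varrho(t)/(2K')$ distinct particles. These lie within $(K'+\sqrt d)\sqrt t$ of $\sqrt Tx$. Since $t^{d/2}\varrho(t)/n_T\to s^{d/2-1}$, the lemma follows.
\end{proof}

\subsection{The proof of part (b)}\label{ss5}

Let $u$ be a limit from part (a). For a suitable $C$, the function
\[
\frac1{s-s_0}+\frac{Cr^2}{(r^2-|x-x_0|^2)^2}
\]
is a supersolution of \eqref{PDE} for $s>s_0$, $|x-x_0|<r$. It is infinite on the parabolic boundary. Letting $s_0\to0$ and $r\to\infty$, we get $u\le1/s$. The comparison principle for bounded solutions then gives, for $M,s,s'>0$,
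\begin{equation}\label{sub}
u(s+s',\cdot)\ge\frac{p_{s'}*(u(s,\cdot)\wedge M)}{1+Ms'},
\end{equation}
because the right-hand side is a subsolution in $s'$.

Take $M=1/s$ and $s'=s$, and use Lemma \ref{lower}. We obtain $\PP(u(2s,x)\ge c_\delta/s)\ge1-\delta$ for all $s$ and $x$. So $u(s,x)\to\infty$ in probability as $s\to0$. Now take expectations in \eqref{sub}, let $s\to0$ with $s+s'$ fixed, and then let $M\to\infty$. This gives $\E u(s,x)\ge1/s$ for all $s$ and $x$. Hence $u=1/s$ almost surely, which proves the first assertion.

For the Poisson limit, put $\ell=\varrho(T)^{-1/d}$, so that $m\le\ell=o(\sqrt T)$. Fix $\eta<1/2$ and restart the free walks at $t_1=(1-\eta)T$. Let $\gamma'$ be their configuration at time $T$. Let $\gamma''$ be its part formed by the labels not disturbed after $t_1$. It is also a part of $\gamma_T$.

The functions $F_r=P_{T-r}f_\ell$ are $m$-slow, have integral $C\ell^d$, and change by a bounded factor within time $m^2$. By Lemma \ref{gain}, for large $T$,
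\[
\mathcal E:=\int_{t_1}^T\E S_r(F_rN)\,dr\le C\eta T\varrho(T)^2\ell^d/g(T)\le C\eta.
\]
The strong Markov property at the first disturbance of each label gives $\E(\gamma'-\gamma'')(f_\ell)\le C\mathcal E$. Dynkin's formula for $S_r(F_r)$ gives $|\E\gamma_T(f_\ell)-\E\gamma'(f_\ell)|\le C\mathcal E$. Hence also $\E(\gamma_T-\gamma'')(f_\ell)\le C\mathcal E$. So $\gamma_T$ and $\gamma'$ agree in $B_{K\ell}$, except with probability $C_K\eta$.

Given $\gamma_{t_1}$, the points of $\gamma'$ are independent. Let $\Lambda$ be a cube. Each point falls in $\ell\Lambda$ with probability $O(1/n_T)$. By Lemma \ref{walk}(b), (c), the sum of these probabilities is $|\Lambda|\,\nu^T_{1-\eta}(p_\eta)+o(1)$ in probability. By the first assertion, it tends to $|\Lambda|/(1-\eta)$. Thus $\gamma'/\ell$ converges to the Poisson state of intensity $1/(1-\eta)$. Letting $\eta\to0$, we get the convergence of $\gamma_T/\ell$. By \eqref{univ}, all local moments of $\gamma_T/\ell$ are bounded, so its correlation measures converge too. \qed

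\section{Proof of Theorem \ref{T3}}\label{S6}

Here $d=1$. We count the disturbances, then identify the limit of finitely many lineages, and finally show that the limit contains no other particles.

\subsection{Counting disturbances}

Fix $s_1>0$. By \eqref{super} and \eqref{univ}, if $K\ge\sqrt T$ and $t\ge1$, the mean number of disturbances that occur in $[-K,K]$ during $[t,s_1T]$ is at most $CK/\sqrt t$. This has two consequences. The first is that, for fixed $\eta,K>0$,
\begin{equation}\label{tight}
\text{the number of disturbances in $\sqrt T[-K,K]$ during $[\eta T,s_1T]$ is tight.}
\end{equation}
The second is that, with probability tending to one, at most $T^{0.45}$ disturbances occur in $[-T^{0.6},T^{0.6}]$ during $[T^{0.4},s_1T]$. By \eqref{early}, w.o.p.\ each label has at most $T^{0.45}$ earlier disturbances. W.o.p.\ no free walk oscillates by more than $T^{0.55}$. On these events, a label that visits $[-T^{0.55},T^{0.55}]$ cannot have entered or left the larger interval. Thus, with probability tending to one,
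\begin{equation}\label{dev1}
\begin{gathered}
\text{every label that visits $[-T^{0.55},T^{0.55}]$ stays within $CT^{0.45}$}\\
\text{of its free walk, while it lives, up to time $s_1T$.}
\end{gathered}
\end{equation}
The same holds if we relabel the particles and restart the walks at a time $s_0T$, $s_0>0$.

\subsection{Finitely many lineages}

\begin{lemma}\label{fin}
At time $s_0T$, $s_0\ge0$, choose $k$ particles as a function of the past. Suppose that their rescaled positions converge in law. Then their rescaled lineages converge in law to coalescing Brownian motions started from the limiting positions.
\end{lemma}

\begin{proof}
Give these particles the labels $1,\dots,k$, and restart the walks. The rescaled free walks converge to Brownian motions $W^1,\dots,W^k$, which are independent given their starting points. Label $i$ disappears only by merging with a label $l<i$.

Pass to a subsequence along which we also have joint convergence of these indices $l$, of the rescaled times of disappearance, and of the counts in \eqref{tight} for all rational $\eta,K,s_1$. By Skorokhod's representation, we may assume that the convergence is almost sure. Denote the limiting times by $\tau_i\in[s_0,\infty]$, with $\tau_1=\infty$.

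If $\tau_i<\infty$, then \eqref{dev1} gives $W^i_{\tau_i}=W^l_{\tau_i}$ for some $l<i$ with $\tau_l\ge\tau_i$. Iterating, we can choose $l$ with $\tau_l>\tau_i$.

Conversely, suppose that $W^i$ and $W^l$ meet strictly before $\tau_i\wedge\tau_l$. Then almost surely $W^i-W^l$ changes sign infinitely often in a compact subinterval of $(s_0,\tau_i\wedge\tau_l)$. By \eqref{dev1}, the number of times the two particles exchange their order in that interval tends to infinity with $T$. Every move has length at most $R$, so each exchange is a disturbance. This contradicts \eqref{tight}. We conclude that
\[
\tau_i=\inf\{s\ge s_0:\ W^i_s=W^l_s\text{ for some }l<i\text{ with }\tau_l>s\}.
\]
After this time the lineage of $i$ follows that of $l$. This is the usual construction of coalescing Brownian motions.
\end{proof}

\subsection{The proof of Theorem \ref{T3}}

By thickness, $X_0^{T,x}/\sqrt T\to x$. So Lemma \ref{fin} gives the convergence of the lineages. For the configurations we compare intensities, following an idea of Newman, Ravishankar and Sun \cite{NRS}.

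By \eqref{univ}, the counting measures $\gamma_{sT}/\sqrt T$ have bounded local moments of all orders. Take a subsequential limit $\nu_s$, jointly with the lineages from a countable dense set of points $x$. Each $\cA_s(x)$ is an atom of $\nu_s$. Thus $\nu_s$ dominates the counting measure of $\cA_s(\R)$. It remains to show that the intensity of $\nu_s$ is at most $(\pi\Sigma s)^{-1/2}$.

Fix $0\le\varphi\in C_c(\R)$, $\eta\in(0,s)$ and $K>0$. The number of particles in $\sqrt T[-K,K]$ at time $\eta T$ is tight. By Lemma \ref{fin}, along a further subsequence their distinct descendants at time $sT$ converge to a finite system of coalescing Brownian motions run for time $s-\eta$. Here we use that almost surely no $\tau_i$ equals $s$. This system can be embedded in an Arratia flow, so its intensity is at most $(\pi\Sigma(s-\eta))^{-1/2}$.

Every other particle at time $sT$ carries a label that was outside $\sqrt T[-K,K]$ at time $\eta T$. If it lies in $\sqrt T\operatorname{supp}\varphi$, then on the event \eqref{dev1} its restarted free walk ends within $o(\sqrt T)$ of this set. By \eqref{univ} and Lemma \ref{walk}(b), the mean number of such walks is at most $C\eta^{-1/2}e^{-cK}$, where the constants depend on $s$ and $\varphi$. Use uniform integrability, and let $T\to\infty$, then $K\to\infty$, then $\eta\to0$. We obtain
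\[
\E\nu_s(\varphi)\le(\pi\Sigma s)^{-1/2}\int\varphi .
\]
Hence $\nu_s$ is almost surely the counting measure of $\cA_s(\R)$. This identifies all joint limits. The moment bounds give the convergence of the correlation measures. \qed

\end{document}
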